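\documentclass[reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\def\R{\mathbb{R}}
\def\Hc{\mathcal{H}}
\def\Gc{\mathcal{G}}
\def\ic{\mathrm{i}}
\def\eps{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Stable boson stars]{Stable boson stars with prescribed charge\\ for the spherically symmetric\\ Einstein--Klein--Gordon system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the nonlinear orbital stability of boson stars in general relativity, for all times, under spherically symmetric perturbations. The stars are obtained by minimizing the ADM mass at fixed charge, with an auxiliary constraint on a scale invariant kinetic energy. A regularity estimate, uniform in time, shows that nearby solutions never reach this constraint, so that global existence and absence of collapse are part of the conclusion. The result applies to: a) the ground states, in an explicit range of charges, and b) every boson star at which the constrained second variation of the mass is coercive.
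\end{abstract}

\maketitle

\section{Introduction}

Let $\phi$ be a complex scalar field of unit mass on a spacetime $(\R\times\R^3,g)$, and consider the Einstein--Klein--Gordon system
\begin{equation}\label{EKG}
\mathrm{Ric}(g)=2\re(d\phi\otimes d\bar\phi)+|\phi|^2g,\qquad \Box_g\phi=\phi .
\end{equation}
We study asymptotically flat, spherically symmetric solutions with a regular center. With $r=|x|$, we write
\[
g=-\sigma^2a\,dt^2+a^{-1}dr^2+r^2g_{S^2},\qquad a=1-\frac{2m}{r},\qquad c=\sigma a .
\]
The state at time $t$ is the pair of radial functions $z=(\phi,p)$, where $p=\partial_t\phi/c$. Set $Z=(\phi,\nabla\phi,p)$ and $e=|\phi'|^2+|p|^2$. The metric is recovered from the state by
\begin{equation}\label{metric}
\begin{gathered}
\sigma(r)=\exp\Big(-\int_r^\infty se\,ds\Big),\qquad
(\sigma m)(r)=\frac12\int_0^r\sigma|Z|^2s^2\,ds,\\
\text{so that}\qquad 2m'=r^2(ae+|\phi|^2),\qquad c(r)=\frac1r\int_0^r\sigma(1-s^2|\phi|^2)\,ds .
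\end{gathered}
\end{equation}
As long as $a>0$, system \eqref{EKG} reduces to
\begin{equation}\label{sys}
\partial_t\phi=cp,\qquad \partial_tp=\dv(c\nabla\phi)-\sigma\phi
\end{equation}
(this reduction goes back to \cite{BCMN}). The flow conserves the ADM mass and the charge,
\begin{equation}\label{MQ}
\begin{aligned}
M(z)&=\frac12\int_0^\infty\sigma|Z|^2r^2\,dr=\frac12\int_0^\infty\big[1-\sigma(1-r^2|\phi|^2)\big]\,dr,\\
Q(z)&=\int_0^\infty\im(\bar\phi p)\,r^2\,dr .
\end{aligned}
\end{equation}
We put $\|f\|^2=\int_0^\infty|f|^2r^2dr$, and we denote by $\Hc^k$ the radial part of $H^{k+1}(\R^3)\times H^k(\R^3)$, with norm $\|z\|_k^2=\sum_{i\le k}\|\nabla^iZ\|^2$. Thus $\Hc^0$ is the energy space. Finally, $\Hc^\infty=\bigcap_k\Hc^k$.

A \emph{boson star} is a standing wave $e^{\ic\omega t}z$ of \eqref{sys}, where $z=(f,\ic\omega f/c)\in\Hc^\infty$, the profile $f\not\equiv0$ is real, and $\inf a>0$. The profile solves
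\begin{equation}\label{star}
-\dv(c\nabla f)+\sigma f=\frac{\omega^2}{c}f .
\end{equation}
We give the same name to the states $e^{\ic s}z$, $s\in\R$. These solutions were found numerically by Kaup \cite{Kaup} and by Ruffini and Bonazzola \cite{RB}, and their existence was proved by Bizo\'n and Wasserman \cite{BW}. They are a standard model of compact objects without a horizon; see the survey \cite{LiPa}. According to the computations, the stars with $f>0$ form a branch along which the mass grows up to $M\approx0.633$, $Q\approx0.653$. Before this point they appear to be stable, both in the linear approximation \cite{GW,LP} and in nonlinear simulations \cite{SS}.

We know of no proof of nonlinear stability for any of these stars. Orbital stability is known for the Newtonian limit \cite{CL} and for the pseudo-relativistic Hartree equation \cite{FJL}, where the stars are global minimizers of the energy. For the full system, the stability of Minkowski space \cite{LM,IP} concerns solutions which disperse. For large spherically symmetric data, the extension principle of \cite{Kom} leaves open the formation of singularities at the center.

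There are two difficulties. First, the mass has no useful global minimum. Indeed, take $0\not\equiv\phi$ supported in $\{r\le s\}$, $s<1$, with $|\phi|\le1$, and $p$ a multiple of $\ic\phi$. Then $a>0$ and $M\le s$, while $Q$ is arbitrary. Second, the mass is supercritical. A perturbation with arbitrarily small energy, if concentrated near the center, makes $2m/r$ close to one. This is the regime in which black holes are known to form for massless fields \cite{C91}. Conservation laws do not prevent a smooth perturbation from concentrating in this way after a long time.

Our starting point is an idea which Noris, Tavares and Verzini \cite{NTV} used for mass-supercritical Schr\"odinger systems, in the spirit of Shatah \cite{Sh}. Besides the conserved masses, they prescribe a kinetic energy, which is \emph{not} conserved. This yields a solvable variational problem, and stability follows by showing that the flow cannot cross suitable levels of the added quantity (see also \cite{BBJV}). For \eqref{sys} the appropriate quantity is the scale invariant kinetic energy
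\[
D(z)=\int_0^\infty re\,dr=-\log\sigma(0).
\]
Let $X$ be the Hilbert space of states with $\|z\|_X^2=\|z\|_0^2+D(z)<\infty$, and define
\begin{equation}\label{mu}
\mu(q,\alpha)=\inf\{M(z):\ z\in X,\ Q(z)=q,\ D(z)\le\alpha\}.
\end{equation}
This problem takes care of the first difficulty.

\begin{theorem}\label{thm1}
Let $\alpha=3/10$ and $0<q\le1/10$. Then $\mu(q,\alpha)$ is achieved. Every minimizer satisfies $D<\alpha$ and is a boson star with $f>0$ and $0<\omega<1$. The set $\Gc_q$ of the minimizers is bounded in $\Hc^1$. Every sequence with $D(z_n)\le\alpha$, $Q(z_n)\to q$ and $M(z_n)\to\mu(q,\alpha)$ has a subsequence converging in $\Hc^0$ to a point of $\Gc_q$.
\end{theorem}

The proof is in Section \ref{sec:var}. To state the stability criterion, let $\Gc$ be a nonempty set of boson stars, bounded in $\Hc^1$ and compact in $\Hc^0$, on which $M\equiv M_*$ and $Q\equiv q$. We write $\dist_0$, $\dist_X$ for the distances in $\Hc^0$, $X$, and we assume that, for some $\rho>0$,
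\begin{equation}\label{well}\tag{Well}
\left.\begin{array}{c}\dist_X(z_n,\Gc)\le\rho\\ M(z_n)\to M_*,\quad Q(z_n)\to q\end{array}\right\}
\quad\Longrightarrow\quad \dist_0(z_n,\Gc)\to0 .
\end{equation}

\begin{theorem}\label{thm2}
Let $\Gc$ be as above. For every $L,\eps>0$ there exists $\delta>0$ with the following property. If
\[
z(0)\in\Hc^\infty,\qquad \|z(0)\|_1\le L,\qquad \dist_0(z(0),\Gc)<\delta,
\]
then the solution of \eqref{sys} exists and is smooth for all $t\ge0$, and
\[
\sup_{t\ge0}\dist_X(z(t),\Gc)\le\eps .
\]
Moreover, $a$ and $\sigma$ are bounded away from zero on $[0,\infty)\times\R^3$.
\end{theorem}

When this conclusion holds, we say that $\Gc$ is \emph{stable}. All smooth perturbations which are small in $\Hc^1$ are admitted, and they may change both mass and charge. The perturbed spacetime contains no trapped sphere, and every outgoing light ray reaches $r=\infty$.

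The mismatch between the two distances in \eqref{well} reflects the second difficulty. In \cite{NTV}, crossing the levels of the kinetic energy costs a definite amount of energy. Here $D$ can be increased at no cost, and the crossing has to be excluded by the dynamics. We do so in Section \ref{sec:stab}, by proving that the radiation falling on the center is bounded in $H^2$, uniformly in time. This estimate requires neither smallness nor decay in time. In particular, we need no information on the oscillation modes of the star.

Section \ref{sec:appl} contains two applications. The first one concerns the ground states.

\begin{theorem}\label{thm3}
The set $\Gc_q$ is stable for every $0<q\le1/10$. Furthermore, there exists $\bar q>0$ such that, for $q\le\bar q$, the set $\Gc_q$ is the orbit $\{e^{\ic s}z_q:s\in\R\}$ of a single boson star.
\end{theorem}

The second one has no restriction on the size of the star. It shows that the usual energy criterion for linear stability \cite{GSS} implies nonlinear stability.

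\begin{theorem}\label{thm4}
Let $z_*$ be a boson star with frequency $\omega$, and let $S=M-\omega Q$. Assume that, for some $\kappa>0$,
\[
S''(z_*)[w,w]\ge\kappa\|w\|_0^2
\]
for every $w\in X$ such that $Q'(z_*)w=0$ and $\re\langle w,\ic z_*\rangle_{\Hc^0}=0$. Then the orbit $\{e^{\ic s}z_*:s\in\R\}$ is stable.
\end{theorem}

The computations in \cite{GW,LP} suggest that this assumption holds on the whole branch, up to the maximal mass. We do not prove this. Nor do we treat asymptotic stability, or perturbations without symmetry.

\subsection*{Notation and preliminaries}
We write $A\lesssim B$ for $A\le CB$, and $A\simeq B$ if also $B\lesssim A$. If $|f|$ is radial, Hardy's inequality and the radial Sobolev inequalities read
\begin{equation}\label{rad}
\|f/r\|\le2\|\nabla f\|,\qquad r|f|^2\le\|\nabla f\|^2,\qquad r^2|f|^2\le\|f\|\|\nabla f\| .
\end{equation}
In particular,
\begin{equation}\label{interp}
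D(z)\le2\|z\|_0\|z\|_1,\qquad r|Z|^2\le\|z\|_1^2,\qquad m(r)\le\frac12\int_0^r|Z|^2s^2\,ds,
\end{equation}
the last inequality because $\sigma$ is nondecreasing. The maps $z\mapsto\log\sigma$ and $z\mapsto r^2|\phi|^2$ are bounded and quadratic from $X$ to $L^1(dr)\cap L^\infty$. Hence $M$ is smooth on $X$, and $\sigma,c,a\in L^\infty$ depend continuously on $z\in X$. By Fubini's theorem, the first variation of the mass is
\begin{equation}\label{dM}
\delta M=\frac12\int_0^\infty\big(c\,\delta e+\sigma\,\delta|\phi|^2\big)r^2\,dr .
\end{equation}
Thus a boson star is a critical point of $M-\omega Q$.

\section{A constrained minimization problem}\label{sec:var}

In this section $\alpha=3/10$ and $0<q\le1/10$. To account for the charge which may escape to infinity, we consider the relaxed problem
\[
\tilde\mu=\inf\{\tilde M(z):\ D(z)\le\alpha\},\qquad \tilde M=M+(q-Q)_+ .
\]
Clearly $\tilde\mu\le\mu(q,\alpha)$. If $D(z)\le\alpha$ and $M(z)\le q$, then \eqref{metric}, \eqref{MQ} and \eqref{rad} give
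\begin{equation}\label{apriori}
\|z\|_0^2\le2e^\alpha q,\quad r^2|\phi|^2\le e^\alpha q<1,\quad \sigma\ge e^{-\alpha}>0.74,\quad c\ge e^{-\alpha}-q>0.64 .
\end{equation}

\begin{lemma}\label{lem:bind}
There exists $\kappa_0>0$, independent of $q$, such that $\mu(q,\alpha)\le q-\kappa_0q^3$.
\end{lemma}

\begin{proof}
By \eqref{MQ},
\begin{equation}\label{M-Q}
M-Q=\frac12\|p-\ic\phi\|^2+\frac12\|\phi'\|^2-\frac12\int_0^\infty(1-\sigma)|Z|^2r^2\,dr .
\end{equation}
Fix a real radial $y\in C_c^\infty(\R^3)$ with $\|y\|=1$, and take $\phi=q^{1/2}\lambda^{3/2}y(\lambda\cdot)$, $p=\ic\phi$, with $\lambda\le1$. Then $Q=q$, $D\le Cq\lambda$, and $M-q\le Cq\lambda^2-C^{-1}q^2\lambda$. It suffices to choose $\lambda$ equal to a small multiple of $q$.
\end{proof}

\begin{lemma}\label{lem:lsc}
Let $z_n$ be a minimizing sequence for $\tilde\mu$. Up to a subsequence, $z_n$ converges weakly in $X$ to a minimizer $z$. If $Q(z)=q$, the convergence is strong in $\Hc^0$.
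\end{lemma}

\begin{proof}
By Lemma \ref{lem:bind}, \eqref{apriori} holds for large $n$. Along a subsequence, $z_n\rightharpoonup z$ in $X$, with $D(z)\le\alpha$, and $\phi_n\to\phi$ in $L^2_{\rm loc}$ and pointwise for $r>0$. We may also assume that the monotone functions $\sigma_n$ converge pointwise to some $\bar\sigma$, and that
\[
E_\infty=\lim_{R\to\infty}\lim_{n\to\infty}\frac12\int_R^\infty|Z_n|^2r^2\,dr
\]
exists. Weak lower semicontinuity gives $\bar\sigma\le\sigma$.

On $r\ge R$ we have $|\log\sigma_n|\le C/R$, and therefore
\[
\int_R^\infty(1-\sigma_n)\,dr\ge\Big(1-\frac CR\Big)\int_R^\infty(s-R)se_n\,ds\ge\Big(1-\frac {C'}R\Big)\int_{R^2}^\infty e_ns^2\,ds .
\]
We split the second expression for $M$ in \eqref{MQ} at $r=R$, use dominated convergence on $(0,R)$, and let $R\to\infty$. This yields
\begin{equation}\label{lsc}
\liminf M(z_n)\ge M(z)+\frac12\int_0^\infty(\sigma-\bar\sigma)(1-r^2|\phi|^2)\,dr+E_\infty .
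\end{equation}
Since $\limsup|Q(z_n)-Q(z)|\le E_\infty$, we obtain $\tilde M(z)\le\tilde\mu$.

If $Q(z)=q$, then $M(z)=\tilde\mu$, and \eqref{lsc} forces $E_\infty=0$ and $\bar\sigma=\sigma$ a.e. The latter means that $\int_r^\infty se_n\to\int_r^\infty se$ for a.e. $r$. Hence $Z_n\to Z$ in $L^2$ on compact subsets of $(0,\infty)$. No energy is lost at the origin, because $\int_0^r e_ns^2ds\le\alpha r$.
\end{proof}

Next we show that the auxiliary constraint is not active.

\begin{lemma}\label{lem:inactive}
Every minimizer $z$ for $\tilde\mu$ satisfies
\begin{equation}\label{Dsmall}
D(z)\le3.5\,\|\phi\|\|\phi'\|\le2.6\,q<\alpha .
\end{equation}
Moreover, $Q(z)=q$, $\|z\|_1\le C$, and $z$ is a boson star with $f>0$ and $0<\omega<1$.
\end{lemma}

\begin{proof}
We apply the Kuhn--Tucker theorem to the minimization of $M+s$ under $s\ge0$, $s\ge q-Q$, $D\le\alpha$. It provides multipliers $\omega\in[0,1]$ and $\tau\ge0$ such that $M'+\frac\tau2D'=\omega Q'$. Here $\omega=1$ if $Q<q$, $\omega=0$ if $Q>q$, and $\tau=0$ if $D<\alpha$. Put $b=c+\tau/r\ge0.64$. Test functions need not vanish at the origin, so that \eqref{dM} gives
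\begin{equation}\label{EL}
bp=\ic\omega\phi,\qquad r^2b\phi'=\int_0^r\Big(\sigma-\frac{\omega^2}{b}\Big)\phi\, s^2\,ds .
\end{equation}
Testing with $\phi$ itself,
\begin{equation}\label{test}
\int_0^\infty(b|\phi'|^2+\sigma|\phi|^2)r^2\,dr=\omega Q\le q .
\end{equation}
By \eqref{apriori}, this implies $\|\phi\|\|\phi'\|\le0.73\,q$. We also have $|\sigma-\omega^2/b|\le1$, whence
\[
\frac{|\phi'(r)|}{r}\le\frac1{0.64}\int_0^1s^2|\phi(sr)|\,ds,\qquad \|\phi'/r\|\le\frac{2}{3\cdot0.64}\|\phi\| .
\]
Since $\int r|\phi|^2dr\le\|\phi\|\|\phi'\|$ by an integration by parts, we find
\[
D\le\frac{1}{0.64^2}\int_0^\infty r|\phi|^2dr+\|\phi'\|\|\phi'/r\|\le3.5\,\|\phi\|\|\phi'\| .
\]
This proves \eqref{Dsmall}. Thus $\tau=0$ and $b=c$.

By \eqref{metric}, $|c'|\lesssim1/r$. Differentiating \eqref{EL} and using the bound on $\phi'/r$, we get $\|z\|_1\le C$. The usual elliptic bootstrap, with the product estimates in Lemma \ref{lem:lwp} below, gives $z\in\Hc^\infty$. Since $\tilde\mu<q$, we have $z\neq0$. Hence $\phi\not\equiv0$, and $\omega>0$ by \eqref{test}.

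The second equation in \eqref{EL} is a linear Volterra equation with real coefficients. So $\phi=e^{\ic s}f$, where $f$ is real, $f(0)>0$, and all the zeros of $f$ are simple. On the other hand $(|\phi|,\ic|p|)$ is a minimizer as well, so that $|f|$ is smooth. Thus $f>0$.

Finally, suppose that $\omega=1$. Then $(r^2cf')'+r^2(c^{-1}-\sigma)f=0$, with $c\le1$ and $c^{-1}-\sigma\ge1-c\ge M/r$ for large $r$. By Sturm comparison with the oscillatory equation $(r^2y')'+Mry=0$, the function $f$ has a zero, a contradiction. Hence $0<\omega<1$, and this forces $Q=q$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
By Lemmas \ref{lem:lsc} and \ref{lem:inactive}, the two problems $\tilde\mu$ and $\mu(q,\alpha)$ have the same value and the same minimizers. A sequence as in the statement is minimizing for $\tilde\mu$. All the assertions now follow from these two lemmas.
\end{proof}

\section{A general stability criterion}\label{sec:stab}

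We first record the local theory in the form that we need.

\begin{lemma}\label{lem:lwp}
Every datum in $\Hc^\infty$ generates a unique maximal solution of \eqref{sys} with values in $\Hc^\infty$, on an interval $[0,T^*)$. The mass and the charge are conserved, and \eqref{EKG} holds as long as $a>0$. If $T^*<\infty$, then $\|z\|_0+A$ is unbounded on $[0,T^*)$, where $A=\sup_r r|Z|^2$.
\end{lemma}

\begin{proof}
System \eqref{sys} is symmetric hyperbolic in $Z$. By \eqref{metric}, its coefficients satisfy $|c|\le1+\|z\|_0^2$ and
\[
\nabla\sigma=x\sigma e,\qquad \nabla c(x)=\int_0^1s\,(x\sigma|Z|^2)(sx)\,ds-x\sigma|\phi|^2 .
\]
The averaging operator appearing here is bounded in $L^\infty$ and in each seminorm $\|r^{-1/2}\nabla^j\cdot\|$. In particular $|\nabla c|+|\nabla\sigma|\lesssim A$.

Let $N_k=\|z\|_k$. By \eqref{rad}, $r^{1/2}|\nabla^iZ|\lesssim N_{i+1}$. If $P$ is one of $e$, $|\phi|^2$, $|Z|^2$, the Leibniz rule and Hardy's inequality give
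\[
\|r^{-1/2}\nabla^j(xP)\|\lesssim A^{1/2}N_j+\sum_{1\le i\le j/2}N_{i+1}N_{j-i}\qquad(j\ge1).
\]
In $\nabla^j(x\sigma P)$, the derivatives falling on $\sigma$ produce further factors $\nabla^i(xe)$. In such a product, all the factors but the highest one have $i\le(j-1)/2$. They are bounded pointwise by $A$ if $i=0$, and by $CN_{i+1}^2$ otherwise. Consequently, for $k\ge1$ and $j+l\le k$,
\[
\big\|(|\nabla^{j+1}c|+|\nabla^{j+1}\sigma|)\nabla^lZ\big\|\le C_k(A,N_{k-1})(1+N_k).
\]
The energy estimate then reads
\begin{equation}\label{tame}
\frac{d}{dt}N_k\le C_k(A,N_{k-1})(1+N_k),\qquad k\ge1 .
\end{equation}
For two states in a bounded subset of $\Hc^1$, \eqref{metric} and \eqref{rad} also give
\[
\|\sigma-\tilde\sigma\|_\infty+\|c-\tilde c\|_\infty+\|r^{-1/2}\nabla(c-\tilde c)\|\lesssim\|z-\tilde z\|_0 .
\]
Recall that $A\le N_1^2$. Thus the standard iteration for symmetric hyperbolic systems \cite{Kato}, with $c,\sigma$ computed from the previous iterate, is bounded in every $\Hc^k$ and contracts in $\Hc^0$, for a time which depends only on $N_1(0)$. The continuation criterion follows from \eqref{tame} by induction on $k$.

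Differentiating $2m'=r^2(ae+|\phi|^2)$ in time and using \eqref{sys}, one finds $\sigma\partial_tm=r^2c^2\re(\bar p\phi')$. This is the $tr$ component of the Einstein equations, and it implies that $M$ is conserved. The $tt$ and $rr$ components are \eqref{metric}, and the angular ones follow from the Bianchi identity. The conservation of $Q$ is immediate from \eqref{sys}.
\end{proof}

The core of the paper is the following estimate. It improves the bound $m\lesssim r^{15/8}$ to $m\lesssim r^2$, uniformly in time.

\begin{proposition}\label{prop:reg}
Let $z$ be a solution as in Lemma \ref{lem:lwp} on $[0,T]$, with $\|z(0)\|_1\le L$. Assume that, for $0\le t\le T$,
\begin{equation}\label{boot}
a\ge1/L,\qquad m\le L\min(1,r^{15/8}).
\end{equation}
Then there is $C$, depending only on $L$, such that for $0\le t\le T$
\[
r|Z|^2\le C\ \text{ if }r\le1,\qquad r|Z|^2\le C(1+T)^4\ \text{ if }r\ge1 .
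\]
\end{proposition}

Until the end of its proof we work in the slab $0\le t\le T$, under these assumptions. Constants may depend on $L$, but never on $T$. Since $r^2|Z|^2\lesssim m'$, we have $\|z(t)\|_0\lesssim1$ and $(\int_0^1|\phi'|dr)^2\lesssim\int_0^1r^{-3/2}m'\,dr\lesssim1$. Together with \eqref{rad}, this gives
\begin{equation}\label{phi}
|\phi|\lesssim(1+r)^{-1}.
\end{equation}

Extend $c$ evenly to $r\in\R$. Let $v$ be constant along the curves $dr/dt=-c$, with $v(0,r)=r$, and put $u(t,r)=v(t,-r)$. These are smooth null coordinates. The center is $\{u=v\}$, and the initial slice is $\{u+v=0\}$. We call the lines $u=\mathrm{const}$ \emph{outgoing} and the lines $v=\mathrm{const}$ \emph{incoming}. We have
\begin{equation}\label{frame}
\partial_v=r_v(\partial_r+c^{-1}\partial_t),\qquad \partial_u=r_u(\partial_r-c^{-1}\partial_t).
\end{equation}
In particular $r_u\,du=r_v\,dv$ along the slices $t=\mathrm{const}$, and $r_v=-r_u=1/2$ at $t=0$.

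Write $g=-4V\,du\,dv+r^2g_{S^2}$, and set
\[
\psi=r\phi,\qquad \theta=\psi_v,\qquad \Gamma=\frac{2m}{r^2}-r|\phi|^2 .
\]
Then $aV=-r_ur_v$, and \eqref{EKG} takes the well known form (see e.g. \cite{Kom})
\begin{gather}
r_{uv}=-V\Gamma,\qquad r_{vv}=r_v(\log V)_v-r|\phi_v|^2,\label{r}\\
(\log V)_{uv}=\frac{4Vm}{r^3}-2\re(\phi_u\bar\phi_v),\label{V}\\
\theta_u=-V\Big(1+\frac\Gamma r\Big)\psi,\qquad (r\phi_u)_v=-r_u\phi_v-V\psi,\label{KG}\\
2m_v=r^2\Big(\frac{a|\phi_v|^2}{r_v}+r_v|\phi|^2\Big),\qquad 2m_u=r^2\Big(\frac{a|\phi_u|^2}{r_u}+r_u|\phi|^2\Big).\label{m}
\end{gather}

\begin{lemma}\label{lem:null}
We have $r_v\simeq-r_u\simeq V\simeq1$. Along outgoing and incoming segments, respectively,
\begin{equation}\label{flux}
\int\big(r^2|\phi_v|^2+|\psi|^2+|\theta|^2\big)\,dv\lesssim1,\qquad \int r^2|\phi_u|^2\,du\lesssim1 .
\end{equation}
If $r\ge R$ and $v\ge v_*$ on an outgoing segment $\{u\}\times I$, then
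\begin{equation}\label{Vv}
\|V_v\|_{L^2(I)}\lesssim R^{-3/2}+v_*^{-1}.
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{m}, along any null segment $m$ is monotone and $\int r^2|\phi|^2|dr|\lesssim1$. With \eqref{boot} and \eqref{phi}, this gives $\int|\Gamma||dr|\lesssim1$. By \eqref{r},
\[
(\log r_v)_u=r_u\Gamma/a,\qquad (\log|r_u|)_v=r_v\Gamma/a .
\]
Every incoming line starts at $t=0$, so that $r_v\simeq1$. Every outgoing line starts at $t=0$ or at the center, where $r_u=-r_v$, so that $-r_u\simeq1$. Then $V\simeq1$, and \eqref{flux} follows from \eqref{m} and \eqref{phi}.

To prove \eqref{Vv}, we integrate \eqref{V} along the incoming lines, starting from $t=0$. There $\partial_v-\partial_u$ is tangential and $r_v$ is constant. Thus $r_{vv}=r_{uv}$, and
\[
|(\log V)_v|=|(\log a)_v|\lesssim r|Z|^2+r^{-2}\qquad\text{at }t=0 .
\]
The line $v$ starts at radius $v\ge\max(R,v_*)$, and $r|Z|\lesssim1$ at $t=0$. Hence this term is $O(v_*^{-1}+R^{-3/2})$ in $L^2(I)$. The integral of $4Vm/r^3$ is $O(r(u,v)^{-2})$, which is $O(R^{-3/2})$ in $L^2(I)$. Finally, $r(u',v)\gtrsim R+u-u'$ for $u'\le u$ and $v\in I$. Using \eqref{flux} in both directions, we obtain
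\[
\int_I\Big(\int|\phi_u||\phi_v|\,du'\Big)^2dv\lesssim\iint r^{-2}|\phi_v|^2\,dv\,du'\lesssim\int_{-\infty}^u\frac{du'}{(R+u-u')^4}\lesssim R^{-3}.\qedhere
\]
\end{proof}

We now estimate the incoming radiation, in a wedge around an incoming line. A plain energy estimate would lose a factor $\log T$, because of slow waves which enter the wedge from the side. Waves of high frequency in $v$ travel almost at the speed of light, and can only leave it. We therefore remove the low frequencies. This is a version of the minimal velocity estimates of scattering theory \cite{HSS}. A related gain of regularity for Schr\"odinger waves of bounded energy is due to Tao \cite{Tao}.

\begin{lemma}\label{lem:ext}
For every $r_1\in(0,1)$ there is $C(r_1)$ such that, on every outgoing segment $\{u_0\}\times I$ contained in $\{r_1\le r\le1\}$,
\[
\|\theta_v\|_{L^2(I)}+\|\theta\|_{L^\infty(I)}\le C(r_1).
\]
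\end{lemma}

\begin{proof}
In this proof the constants depend on $r_1$ as well, and $|\cdot|_s$ is the norm of $L^s(dv)$.

\smallskip
\noindent\underline{Step 1: the wedge.} Fix $v_0\in I$, and note that $v_0\ge\max(r_1,|u_0|)$. Put
\[
Y=1+u_0-u,\qquad Y_*=1+u_0+v_0\lesssim v_0,\qquad s=\frac{v-v_0}{Y}.
\]
The wedge consists of the points of the slab with $Y\ge1$ and $|s|\le3\kappa$, where $\kappa=\kappa(r_1)>0$ is small. We claim that, in the wedge,
\begin{equation}\label{wedge}
r\gtrsim Y,\qquad Y\le2Y_*,\qquad v\gtrsim Y_* .
\end{equation}
If $u\ge-v_0$, moving first to $(u,v_0)$ and then to $(u,v)$ shows that $r\ge r_1+C^{-1}(Y-1)-C\kappa Y$. If $u<-v_0$, then $r\ge|u|\gtrsim Y$. The second inequality follows from $0\le u+v\le Y_*-Y+3\kappa Y$, and it implies the third one.

Moreover, if $2\le Y\le Y_*/2$, then the whole segment $|s|\le3\kappa$ lies in the slab. Indeed, it does not meet the center, and $u+v>0$ on it. Also, the time slice through $(u_0,v_0)$ meets the outgoing line $u$ at $v\ge v_0+C^{-1}(Y-1)\ge v_0+3\kappa Y$.

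By \eqref{Vv} and \eqref{wedge}, on each outgoing section of the wedge,
\begin{equation}\label{lambda}
|V_v|_2\lesssim\lambda:=Y^{-3/2}+Y_*^{-1},\qquad\text{and}\qquad\int_1^{2Y_*}\lambda\,dY\lesssim1 .
\end{equation}
Differentiating \eqref{KG}, and using \eqref{m} and $|\psi|\lesssim1$, we find
\begin{equation}\label{theta}
\theta_{uv}+V\theta=F_0,\qquad |F_0|\lesssim|V_v|+Y^{-2}\big(|\psi|+|\theta|+|\theta|^2\big).
\end{equation}

Let $W$ be smooth, even and nonincreasing in $|s|$, with $W=1$ for $|s|\le\kappa$ and $W=0$ for $|s|\ge2\kappa$. Set $w=W(s)$ and $\beta=|W'(s)|^{1/2}$. Both $w^{1/2}$ and $\beta$ are Lipschitz in $v$, with constant $C/Y$, and
\begin{equation}\label{w}
w_u\le-\kappa\beta^2/Y,\qquad |w_v|=\beta^2/Y .
\end{equation}
Any solution of $\chi_{uv}+V\chi=F$ satisfies
\begin{equation}\label{id}
(w|\chi_v|^2)_u+(wV|\chi|^2)_v=w_u|\chi_v|^2+w_vV|\chi|^2+wV_v|\chi|^2+2w\re(F\bar\chi_v).
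\end{equation}

\smallskip
\noindent\underline{Step 2: the two ends of the wedge.} Let $E(u)=\int w|\theta_v|^2dv$, the integral being over the section of the wedge. At the left endpoint of a section either $w=0$, or $t=0$ and $|\theta|\lesssim1$. By \eqref{flux}, it follows that
\begin{equation}\label{sup}
|w^{1/2}\theta|_\infty\lesssim1+E^{1/4},\qquad\text{and so}\qquad |w^{1/2}F_0|_2\lesssim\lambda(1+E^{1/4}).
\end{equation}
We integrate \eqref{id} with $\chi=\theta$. Since $V>0$, the flux through $t=T$ has a favorable sign. The flux through $t=0$ is bounded: there $2\theta=\psi'+rp$ and $\theta_v=\partial_r\theta+\theta_u$, and both are bounded in $L^2(dr)$ because $\|z(0)\|_1\le L$. Hence, for $u'<u\le u_0$,
\[
E(u)\le E(u')+C+C\int_{u'}^u(Y^{-1}+\lambda)(1+E).
\]
By Gronwall's lemma, $E\lesssim1$ for $Y\ge Y_*/2$, and $E(u_0)\lesssim1+E(u_0-1)$. If $Y_*\le4$, this shows that $E(u_0)\lesssim1$. Otherwise we still have to cross the range $2\le Y\le Y_*/2$.

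\smallskip
\noindent\underline{Step 3: the middle of the wedge.} Fix $\Lambda$ with $\kappa\Lambda^2\ge2\sup V$. Let $K,K_1$ be Schwartz functions on $\R$ such that $\hat K=1$ on $[-2\Lambda,2\Lambda]$, while $0\le\hat K_1\le1$ is supported in that interval and equals $1$ on $[-\Lambda,\Lambda]$. Let $\zeta=\zeta(s)$ be a cutoff supported in $|s|<3\kappa$, equal to $1$ for $|s|\le5\kappa/2$. With convolutions in $v$, define
\[
\chi=\zeta\theta-K*(\zeta\theta),\qquad \tilde E(u)=\int w|\chi_v|^2dv .
\]
By \eqref{flux}, $K*(\zeta\theta)$ is bounded in $H^1(\R)$. Therefore $|\chi|_2\lesssim1$, $1+\tilde E\simeq1+E$, and $|w^{1/2}\chi|_\infty\lesssim1+E^{1/4}$. On the support of $w$ we have $\chi_{uv}+V\chi=F$, where
\begin{align*}
F={}&F_0-K*(\zeta F_0)+\big[K*(V\zeta\theta)-V\,K*(\zeta\theta)\big]\\
&-K'*(\zeta_u\theta)-K*(\zeta_v\theta_u).
\end{align*}
By \eqref{theta}, $\zeta F_0$ is $O(\lambda)$ in $L^1+L^2$, so that $|K*(\zeta F_0)|_2\lesssim\lambda$. The bracket obeys the same bound, because $|V(u,v)-V(u,v')|\lesssim\lambda|v-v'|^{1/2}$. The last two terms are $O(Y^{-2})$ in $L^2$ on the support of $w$. Indeed, $\theta$ and $\theta_u$ are bounded in $L^2$, and the derivatives of $\zeta$ are supported at distance at least $\kappa Y/2$ from that set. In conclusion,
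\[
\int\big(w|V_v||\chi|^2+2w|F||\chi_v|\big)\,dv\lesssim\lambda(1+\tilde E).
\]

It remains to treat the derivatives of $w$ in \eqref{id}. Since $K_1*\chi=0$, the Lipschitz bound on $\beta$ gives
\[
|K_1*(\beta\chi)|_2=|K_1*(\beta\chi)-\beta\,K_1*\chi|_2\lesssim Y^{-1}.
\]
By Plancherel's theorem,
\[
|\beta\chi|_2\le\Lambda^{-1}|(\beta\chi)_v|_2+CY^{-1}\le\Lambda^{-1}|\beta\chi_v|_2+C'Y^{-1}.
\]
Using \eqref{w} and the choice of $\Lambda$, we deduce that
\[
\int\big(w_u|\chi_v|^2+w_vV|\chi|^2\big)dv\le\frac{2\Lambda^{-2}\sup V-\kappa}{Y}|\beta\chi_v|_2^2+\frac{C}{Y^3}\le\frac C{Y^3}.
\]
Thus $d\tilde E/du\lesssim\lambda(1+\tilde E)$ for $2\le Y\le Y_*/2$. By \eqref{lambda} and Step 2, we conclude that $E(u_0)\lesssim1$.

Together with \eqref{sup}, this proves the desired bound on $I\cap[v_0-\kappa,v_0+\kappa]$. Since $|I|\lesssim1$, a bounded number of these intervals covers $I$.
\end{proof}

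To carry this bound down to the center, we use Christodoulou's variable $h=\theta/r_v$ \cite{C86,C93}.

\begin{proof}[Proof of Proposition \ref{prop:reg}]
In this proof the subscript $r$ denotes the derivative $r_v^{-1}\partial_v$ along the outgoing lines. Put $k=h-\phi=r\phi_r$ and $\nu=V/r_v\simeq1$. From \eqref{r}--\eqref{m} we obtain
\begin{equation}\label{h}
\begin{gathered}
h_u=\nu(\Gamma k-\psi),\qquad (rk)_r=rh_r,\qquad \nu_r=\nu|k|^2/r,\\
2m_r=a|k|^2+|\psi|^2,\qquad \Gamma_r=-\frac{4m}{r^3}+\frac{a|k|^2}{r^2}-2\re(\bar\phi k).
\end{gathered}
\end{equation}
Let
\[
J^2=1+\sup\int|h_r|^2dr,
\]
the supremum being over the outgoing segments of the slab contained in $\{r\le1\}$. It is finite, since the solution is smooth. We claim that $J\lesssim1$.

\smallskip
\noindent\underline{Step 1: estimates along an outgoing line, for $r\le1$.} The line starts at the center or at $t=0$. In both cases $|k|\lesssim r_0^{1/2}$ at its initial radius $r_0\ge0$. Integrating $(rk)_r=rh_r$ and using Hardy's inequality in one dimension, we get
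\begin{equation}\label{k}
|k|\lesssim Jr^{1/2},\qquad \int\big(|k/r|^2+|k_r|^2\big)\,dr\lesssim J^2 .
\end{equation}
Since $|k|^2\lesssim m_r$, integrating $(|k|^2)_r$ also gives
\[
|k|^2\lesssim r+Jm^{1/2}\lesssim Jr^{15/16}.
\]
Now $h_{vu}=r_vG$, with $G=[\nu(\Gamma k-\psi)]_r$. By \eqref{boot}, \eqref{phi} and \eqref{h}, we have $|\Gamma|\lesssim r^{-1/8}$ and
\[
|G|\lesssim r^{-1/8}\big(|k_r|+|k|/r\big)+|k|^3/r^2+1 .
\]
Using $|k|^6\lesssim J^2r^{15/8}m_r$, we infer that, for $s\le1$,
\begin{equation}\label{G}
\int_{r\le s}r^{1/2}|G|^2dr\lesssim s^{1/4}J^2+J^2\int_{r\le s}r^{-13/8}m_r\,dr\lesssim s^{1/4}J^2 .
\end{equation}
In the last step we integrated by parts and used \eqref{boot}.

\smallskip
\noindent\underline{Step 2: the bound on $J$.} Let $r_1$ be small. On outgoing segments contained in $\{r_1\le r\le1\}$ we have $\|h_v\|_{L^2}\le C(r_1)$. This follows from $h_v=(\theta_v-hr_{vv})/r_v$, Lemma \ref{lem:ext}, \eqref{r} and \eqref{Vv}. On the initial slice, $h=\psi'+rp$, and $h_v$ is the sum of its tangential derivative and of $h_u$. So $h_v$ is bounded in $L^2(dr)$ there as well.

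Let $\{u_1\}\times I$ be an outgoing segment in $\{r\le r_1\}$. We follow each incoming line $v\in I$ backwards, until it meets $u=u_1-C_2r_1$ or $t=0$. The constant $C_2$, independent of $r_1$, is chosen so that $r\ge r_1$ in the first case. We have $r\le C_3r_1\le1$ along the way. By the Cauchy--Schwarz inequality, the square of the variation of $h_v$ along such a line is at most $C\int r^{1/2}|G|^2du$. Integrating in $v$ and using \eqref{G}, we find
\[
\int_I|h_v(u_1,v)|^2dv\le C(r_1)+Cr_1^{1/4}J^2 ,
\]
where the second constant does not depend on $r_1$. Hence $J^2\le C(r_1)+Cr_1^{1/4}J^2$. The claim follows by fixing $r_1$ small enough.

\smallskip
\noindent\underline{Step 3: conclusion.} By \eqref{k}, $|\phi_v|\lesssim r^{-1/2}$ for $r\le1$. The second equation in \eqref{KG}, integrated from the center or from $t=0$, gives the same bound for $\phi_u$. In view of \eqref{frame}, $r|Z|^2\lesssim1$ for $r\le1$.

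Since $c\le1$, the radius varies by at most $T$ along a null segment of the slab. For $r\ge1$, the two equations in \eqref{KG} then give $|\theta|\lesssim1+T$ and $|r\phi_u|\lesssim(1+T)^2$. This proves the second bound.
\end{proof}

We can now show that the auxiliary constraint is never reached.

\begin{proof}[Proof of Theorem \ref{thm2}]
By \eqref{interp}, $\Gc$ is compact in $X$. After decreasing $\rho$, we find $C_0$ such that $a,\sigma\ge1/C_0$ and $M\le C_0$ whenever $\dist_X(z,\Gc)\le\rho$, and such that $r|Z|^2\le C_0$ on $\Gc$. We may assume that $L\ge2C_0+2$. Let $C_1\ge L^2$ be a constant for which Proposition \ref{prop:reg} holds.

Consider any state such that
\begin{equation}\label{in}
\dist_0(z,\Gc)\le\eta,\qquad r|Z|^2\le C_1\ \text{ for }r\le1,
\end{equation}
and let $z_*\in\Gc$ be a closest point in $\Hc^0$. Splitting the integral at $r=\eta$, we see that $D(z-z_*)\le C\eta$. By \eqref{interp}, for $r\le1$,
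\[
m\le\min(C_1r^2,\,C_0r^2+\eta^2)\le\big(C_0+C_1^{15/16}\eta^{1/8}\big)r^{15/8}.
\]
We fix $\eta>0$ so small that \eqref{in} implies
\begin{equation}\label{out}
\dist_X(z,\Gc)\le\min(\eps,\rho/2),\qquad m\le\frac L2\min(1,r^{15/8}).
\end{equation}
By \eqref{well}, there is $\delta'>0$ such that
\begin{equation}\label{gap}
\dist_X(z,\Gc)\le\rho,\quad |M(z)-M_*|+|Q(z)-q|\le\delta'\quad\Longrightarrow\quad\dist_0(z,\Gc)\le\eta .
\end{equation}
Finally, by \eqref{interp} and the continuity of $M$ and $Q$ on $X$, we can choose $\delta\le\eta$ so that the data in the statement satisfy $|M-M_*|+|Q-q|\le\delta'$. These data satisfy \eqref{in}, and hence \eqref{out}.

Suppose that, on some interval $[0,T]\subset[0,T^*)$,
\begin{equation}\label{boot2}
\dist_X(z(t),\Gc)\le\rho,\qquad m\le L\min(1,r^{15/8}).
\end{equation}
The conservation laws and \eqref{gap} give the first condition in \eqref{in}, and Proposition \ref{prop:reg} gives the second one. Thus \eqref{out} holds on $[0,T]$, and it improves \eqref{boot2} strictly. Since $t\mapsto z(t)$ is continuous in $\Hc^1$, both $\dist_X(z(t),\Gc)$ and $\sup_rm/\min(1,r^{15/8})$ are continuous in $t$. Therefore \eqref{out} holds on all of $[0,T^*)$. Proposition \ref{prop:reg} and Lemma \ref{lem:lwp} now imply that $T^*=\infty$.
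\end{proof}

\section{Applications}\label{sec:appl}

\subsection{Ground states and the case of small charges}

For a radial function $y$, let
\[
\Phi_y(x)=\frac1x\int_0^xs^2y^2\,ds+\int_x^\infty sy^2\,ds .
\]
The Newtonian limit of \eqref{star} is the Choquard equation
\begin{equation}\label{choq}
-\Delta y+\lambda y=2\Phi_y\,y\qquad\text{in }\R^3 .
\end{equation}
We use two known facts. For every $\lambda>0$, equation \eqref{choq} has exactly one positive radial solution $y_\lambda\in H^1$ \cite{Lieb,Len}. Its linearization $L_+$ at $y_\lambda$ has no kernel among real radial functions \cite{Len}. Being a relatively compact perturbation of $-\Delta+\lambda$, the operator $L_+:H^2_{\rm rad}\to L^2_{\rm rad}$ is then invertible. By scaling, $\|y_\lambda\|^2=\lambda^{1/2}\|y_1\|^2$.

\begin{proof}[Proof of Theorem \ref{thm3}]
By \eqref{Dsmall}, a neighborhood of $\Gc_q$ in $X$, of some fixed radius, is contained in $\{D\le\alpha\}$. Hence Theorem \ref{thm1} implies that $\Gc_q$ is compact in $\Hc^0$ and satisfies \eqref{well}. The stability follows from Theorem \ref{thm2}.

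It remains to prove uniqueness for small $q$. As in \cite{Len}, we pass to the nonrelativistic limit. Given $(f,\ic\omega f/c)\in\Gc_q$ with $f>0$, put $x=qr$ and
\[
f=q^2y(x),\qquad c=1-q^2U(x),\qquad \sigma=1-q^2\Sigma(x),\qquad \omega^2=1-q^2\lambda .
\]
Then
\begin{equation}\label{Sigma}
\Sigma=q^{-2}\Big[1-\exp\Big(-q^2\int_x^\infty s\big(\omega^2c^{-2}y^2+q^2y'^2\big)ds\Big)\Big],
\end{equation}
while \eqref{metric}, \eqref{star} and the condition $Q=q$ become
\begin{equation}\label{scaled}
\begin{gathered}
c\Delta y-q^2(\Sigma+\sigma x^2y^2-U)\frac{y'}{x}=\frac{\lambda-U-\Sigma+q^2U\Sigma}{c}\,y,\\
U=\frac1x\int_0^x(\Sigma+\sigma s^2y^2)\,ds,\qquad \omega\int_0^\infty c^{-1}y^2x^2\,dx=1 .
\end{gathered}
\end{equation}
For $q=0$ one has $U+\Sigma=2\Phi_y$, and \eqref{scaled} is \eqref{choq} with $\|y\|=1$.

\smallskip
\noindent\underline{Step 1: convergence as $q\to0$.} By \eqref{M-Q}, Lemma \ref{lem:bind} and $1-\sigma\le D$,
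\[
\tfrac12\|f'\|^2+\kappa_0q^3\le CqD .
\]
By \eqref{Dsmall}, $D\lesssim q^{1/2}\|f'\|$. Hence $\|f'\|\lesssim q^{3/2}$ and $D\simeq q^2$. Thus $y$ is bounded in $H^1$, $\|y\|\simeq1$, and $0\le\Sigma\lesssim\min(1,1/x)$. Also $U$ is bounded and tends to zero at infinity, uniformly in $q$. Testing \eqref{star} with $f$, we get $0\le\lambda\lesssim1$. Then \eqref{scaled} and Hardy's inequality bound $y$ in $H^2$.

Along a subsequence of any sequence $q\to0$, we have $\lambda\to\bar\lambda$ and $y\rightharpoonup\bar y\ge0$ in $H^2$. The functions $\Sigma$ and $U$ converge uniformly, and $(U+\Sigma)y\to2\Phi_{\bar y}\bar y$ in $L^2$. So $(\bar y,\bar\lambda)$ solves \eqref{choq}. Moreover, $\int x\bar y^2dx=\lim D/q^2>0$, whence $\bar y>0$. Since $\Phi_{\bar y}\gtrsim1/x$ at infinity, Sturm comparison excludes $\bar\lambda=0$. Inverting $-\Delta+\lambda$, we obtain $y\to\bar y$ in $H^2$. In particular $\|\bar y\|=1$, and this determines $\bar\lambda$ and $\bar y=y_{\bar\lambda}$.

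\smallskip
\noindent\underline{Step 2: local uniqueness.} We regard $\Sigma$ as the function of $(q,y,U,\lambda)$ defined by \eqref{Sigma}. By \eqref{rad}, system \eqref{scaled} is then given by a $C^1$ map
\[
\R\times H^2_{\rm rad}\times C_b([0,\infty))\times\R\longrightarrow L^2_{\rm rad}\times C_b([0,\infty))\times\R,
\]
defined near the limit found in Step 1. At that point, after eliminating the variation of $U$, its derivative in $(y,\lambda)$ is, up to a sign,
\[
(\xi,\ell)\mapsto\big(L_+\xi+\ell\bar y,\ 2\langle\bar y,\xi\rangle\big).
\]
This operator is invertible, because $L_+\partial_\lambda y_\lambda=-y_\lambda$ and $\partial_\lambda\|y_\lambda\|^2\ne0$. By the implicit function theorem, for small $q$ system \eqref{scaled} has only one solution near the limit. By Step 1, all the minimizers with $f>0$ coincide with it.
\end{proof}

\subsection{Stars with coercive second variation}

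The mass is smooth on $X$, but its second variation is only assumed to be coercive in $\Hc^0$. The next lemma reconciles the two norms.

\begin{lemma}\label{lem:taylor}
Let $z_*\in\Hc^1$. The form $M''(z_*)$ is bounded on $\Hc^0$, and for $\|w\|_X\le1$
\[
M(z_*+w)=M(z_*)+M'(z_*)w+\tfrac12M''(z_*)[w,w]+O\big(\|w\|_X\|w\|_0^2\big).
\]
\end{lemma}

\begin{proof}
For the state $z_*+w$, write $\sigma=\sigma_*\exp(-d_1-d_2)$ and $r^2|\phi|^2=r^2|\phi_*|^2+n_1+n_2$, where the index is the degree in $w$. By \eqref{rad} and Fubini's theorem, $d_1$ and $n_1$ are $O(\|w\|_0)$ in $L^1(dr)\cap L^\infty$, and $n_2$ is $O(\|w\|_0^2)$ in the same space. Furthermore,
\[
\|d_2\|_{L^1(dr)}\le\|w\|_0^2,\qquad \|d_2\|_\infty\le\|w\|_X^2 .
\]
We expand the exponential in the second expression for $M$ in \eqref{MQ}. In each term we estimate one factor in $L^1$, choosing $d_2$ whenever it is present, and all the others in $L^\infty$. The terms of degree two are $O(\|w\|_0^2)$, and those of higher degree sum up to $O(\|w\|_X\|w\|_0^2)$.
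\end{proof}

\begin{proof}[Proof of Theorem \ref{thm4}]
We check \eqref{well} for the orbit $\Gc$ of $z_*$. Testing \eqref{star} with $f$ gives $\omega q>0$, where $q=Q(z_*)$. In particular $q\ne0$.

Let $z_n$ satisfy the assumptions in \eqref{well}. After a change of phase, $z_*$ is a point of $\Gc$ closest to $z_n$ in $\Hc^0$. Then $w_n=z_n-z_*$ satisfies $\re\langle w_n,\ic z_*\rangle_{\Hc^0}=0$. Moreover $\|w_n\|_X\le C\rho$, since the two distances are equivalent on the circle $\Gc$. Let
\[
s_n=\frac{Q'(z_*)w_n}{2q}=\frac{Q(z_n)-q-Q(w_n)}{2q}=o(1)+O(\|w_n\|_0^2).
\]
The coercivity assumption applies to $w_n-s_nz_*$. Since $S'(z_*)=0$, Lemma \ref{lem:taylor} yields
\[
o(1)=S(z_n)-S(z_*)\ge\frac\kappa4\|w_n\|_0^2-Cs_n^2-C\rho\|w_n\|_0^2 .
\]
If $\rho$ is small, this implies $\|w_n\|_0\to0$. Thus \eqref{well} holds, and Theorem \ref{thm2} applies.
\end{proof}

\end{document}
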